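# A Superquadratic Lower Bound for Pattern Matching with $k$ Edits

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $k$-edit pattern matching problem asks whether a text of length $n$ has a fragment within edit distance $k$ of a pattern of length $m$. It can be solved in $\tilde O(n+\frac nm k^3)$ time, while the best conditional lower bound, $\frac nm k^{2-o(1)}$, is inherited from comparing two strings. It has been open whether the exponent 2 can be attained. We show that it cannot, unless satisfiability of Boolean formulas can be decided exponentially faster than by exhaustive search. Under this assumption, the problem requires $\frac nm\min\{k^{8/3},k^{4/3}m^{2/3}\}\cdot m^{-o(1)}$ time, even over four letters. Our construction turns aligned misperiods, which also arise in circular pattern matching [Charalampopoulos et al., FCT 2019], into a way of evaluating formulas.

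## 1 Introduction

Searching a text for approximate copies of a pattern is one of the oldest tasks in string processing. In its standard form, we are given a text $T$ of length $n$, a pattern $P$ of length $m$ and a threshold $k$. We look for fragments of $T$ that can be obtained from $P$ by at most $k$ insertions, deletions and substitutions.

Sellers [17] solved this problem in $O(nm)$ time in 1980, and Landau and Vishkin [16] reduced the time to $O(nk)$. Cole and Hariharan [11] achieved $O(n+\frac nm k^4)$. More than twenty years later, Charalampopoulos, Kociumaka and Wellnitz described the structure of approximate occurrences [8] and lowered the exponent of $k$ to $3.5$ [9]. In November 2026, Kociumaka [13] obtained $O(n+\frac nm k^3\log^2k)$ time. The last three algorithms work in the PILLAR model, and hence also on compressed and dynamic strings.

Lower bounds have not kept pace. The edit distance of two strings requires almost quadratic time under the Orthogonal Vectors Hypothesis [3]. The same holds if formula satisfiability admits no exponential speed-up [2]; see also [1]. Padding then excludes $O(n+\frac nm k^{2-\varepsilon})$ time for pattern matching [9]. Closing the gap to this bound is the main open problem of [9], and [13] asks again how far the exponent can be reduced.

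There are two reasons to hope for the exponent 2: **(i)** two strings can be compared in $O(n+k^2)$ time [15], and **(ii)** pattern matching with $k$ mismatches takes $\tilde O(n+\frac nm k^2)$ time or less [12]. We prove that, nevertheless, the exponent is at least $8/3$. For $k=m^{\kappa+o(1)}$ with any fixed $\kappa\in(3/8,1)$, we obtain the lower bound
$$\tfrac nm\min\{k^{8/3},\,k^{4/3}m^{2/3}\}\cdot m^{-o(1)},$$
which exceeds $n+\frac nm k^2$ by a polynomial factor throughout this range. It holds for the decision version with unit costs over four letters. We do not determine where in $[8/3,3]$ the optimal exponent lies.

Our assumption is the hardness of formula satisfiability, as in [2]. We do not use the Strong Exponential Time Hypothesis, whose refutation was announced in October 2026 (see the account in [10]). That hypothesis concerns CNF formulas of bounded width, whereas we allow arbitrary formulas of subexponential size. To our knowledge, no exponential speed-up is known for these.

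**Our approach.** Our construction has a parallel in the circular pattern matching algorithm of Charalampopoulos et al. [7], which builds on the work of Bringmann, Künnemann and Wellnitz [5]. In its periodic case, the pattern and the text follow a common period except at a few *misperiods*. Each misperiod has a fixed cost unless it is aligned with a misperiod of the other string. The quadratically many pairs that may be aligned are checked separately, using *anchors*. We design strings in which similar pairs carry out a computation.

Suppose that $m\approx k^2$. Our pattern and text are within $O(k)$ edits of powers of a block $Q$ of length about $k$. The block is in turn a power of $\mathtt{abc}$ with about $k^{1/3}$ misperiods. Two anchors force every occurrence to drift by exactly one block. The cheapest way to drift is to embed a long piece of the pattern into the text as a subsequence.

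In this embedding, each unaligned misperiod adds one short period to the drift, so the drift lasts for about $k^{2/3}$ blocks. In each of these blocks, one new pair of misperiods comes close. Whether the pair aligns is the outcome of one instruction of a program that evaluates a formula. The drift can start at about $k$ places in the pattern and $k$ places in the text. Hence one instance tests about $k^2\cdot k^{2/3}$ assignments.

Splitting the variables and listing partial assignments is due to Williams [18], and gate-by-gate encodings of formulas in strings appear in [1]. Subsequence embeddings were used for a quadratic lower bound by Bille et al. [4], and related dynamics on periodic words were studied by Bukh and Cox [6].

## 2 Preliminaries

Positions are numbered from 0. We write $X\sqsubseteq Y$ if $X$ is a subsequence of $Y$. An *alignment* of two strings is a sequence of matches, substitutions, insertions and deletions that transforms one into the other. Its *cost* is the number of operations other than matches. A letter is *unmatched* if it takes part in no match. We use two simple facts.

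* The cost is at least the number of unmatched letters of either string.
* Removing an unmatched letter from its string yields an alignment of no greater cost.

> **$k$-Edit-Match Problem**
>
> **Input:** Text $T$ of length $n$, pattern $P$ of length $m$, and positive integer $k$.
>
> **Output:** Whether $P$ has a *$k$-occurrence* in $T$, that is, an alignment of cost at most $k$ with a fragment of $T$.

A *formula* is a binary tree with $\wedge$ and $\vee$ gates and with literals at the leaves. Its *size* is its number of leaves.

**Formula-SAT Hypothesis** (cf. [2])**.** There is no $\delta>0$ for which satisfiability of formulas with $\nu$ variables and size $2^{o(\nu)}$ can be decided in $O(2^{(1-\delta)\nu})$ time.

Our reduction is deterministic, so the hypothesis and the result can both be read for deterministic or for randomized algorithms.

### 2.1 Anatomy of Greedy Scans

The *greedy scan* of $X$ in $Y$ maps each letter of $X$ to its first occurrence in $Y$ after the image of the previous letter. No embedding of $X$ into $Y$ maps a letter to the left of its greedy image. To make scans always defined, we imagine that $Y$ is followed by $(\mathtt{abc})^\infty$.

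Our strings are built from four kinds of *cells*. Long and short cells play the role of misperiods.

| Cell | plain | long | short | toll |
|---|---|---|---|---|
| String | $\mathtt{abc}$ | $\mathtt{aabc}$ | $\mathtt{ac}$ | $\mathtt{c}$ |
| Weight | 1 | 2 | 1 | 1 |

Tolls occur only in the pattern. A text cell may be preceded by a *spare* letter $\mathtt b$, which belongs to no cell. A spare letter never follows a short cell.

The letter $\mathtt c$ occurs exactly at the ends of cells. Thus, in a greedy scan, each pattern cell *starts on* some text cell and consumes a whole number of text cells. We speak of a *collision* when

* a long cell starts on a long or short cell, or
* a short cell or a toll starts on a short cell.

The *level* of a text cell is the number of non-short cells before it. The *level* of a pattern cell is the total weight of the cells before it, minus the number of collisions that they have caused.

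The next lemma is the subsequence counterpart of the fact, used in [7], that unaligned misperiods contribute independently.

**Lemma 1.** *Every pattern cell starts on a text cell of the same level. The last text cell consumed by a plain cell is not short.*

*Proof.* A toll or a short cell consumes only the cell it starts on. A plain cell takes its $\mathtt a$ from the cell it starts on, and its $\mathtt{bc}$ from the first non-short cell from there on. A long cell that starts on a long cell consumes only that cell. Any other long cell takes one $\mathtt a$ from the cell it starts on, and then behaves as a plain cell that starts on the next one.

Spare letters are never used, because the scan looks for a $\mathtt b$ beyond the current cell only if that cell is short. In every case, the number of non-short cells consumed is the weight of the pattern cell, less one if there is a collision. ∎

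## 3 Formulas as Counter Programs

We reduce from the following auxiliary problem.

> **Four-List-SAT Problem**
>
> **Input:** A formula $\Phi$ of size $\sigma$ whose variables are split into four groups, and non-empty lists $E,F,U,V$ of assignments to the respective groups.
>
> **Output:** Whether some quadruple in $E\times F\times U\times V$ satisfies $\Phi$.

A *counter program* is a sequence of instructions $(\theta,z)$, where $\theta$ is an integer and $z$ is a literal or the constant 0. Under an assignment, this instruction increments a counter $\gamma$ if $\gamma=\theta+z$, and does nothing otherwise.

Let $\mathrm{Push}(i,j)$ be the program $(i,0),(i+1,0),\dots,(j-1,0)$. It maps every value in $[i,j]$ to $j$ and fixes all other values. By $\Pi\oplus i$ we denote the program $\Pi$ with $i$ added to every $\theta$.

**Lemma 2.** *Given $\Phi$, one can compute in polynomial time an integer $w\in[2,2\sigma]$ and a program $\Pi$ of length $O(\sigma^2)$ such that, under every assignment:*

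1. *every instruction satisfies $0\le\theta+z<w$;*
2. *started from 0, the program ends at $w$ if $\Phi$ is true, and at $w-1$ otherwise.*

*Proof.* We use induction on $\Phi$. For a literal $\ell$, take $w=2$ and the program $(0,\neg\ell),(1,0),(0,0)$.

For $\Phi_1\wedge\Phi_2$, take $w=w_1+w_2$ and the program
$$\Pi_1,\quad \Pi_2\oplus w_1,\quad \mathrm{Push}(w_1-1,w-1).$$
If $\Phi_1$ is false, the second part leaves the counter at $w_1-1$ and the third moves it to $w-1$. Otherwise, the second part evaluates $\Phi_2$ and the third has no effect.

For $\Phi_1\vee\Phi_2$, take $w=w_1+w_2-1$ and the program
$$\Pi_1,\quad \mathrm{Push}(w_1,w),\quad \Pi_2\oplus(w_1-1).$$
If $\Phi_1$ is true, the counter moves to $w$ and stays there. Otherwise, it remains at $w_1-1$ until the third part evaluates $\Phi_2$.

Both constructions preserve property 1 and add $O(\sigma)$ instructions. ∎

Call $(-1,0)$ the *idle* instruction and put $\lambda=w-1$. A *round* executes 15 idle instructions, $\mathrm{Push}(1,w)$, $\Pi$ and one more idle instruction. It then subtracts $\lambda$ from the counter.

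A round started from 0 ends at the truth value of $\Phi$, and a round started from 1 ends at 1. Hence **a sequence of rounds started from 0 ends at 1 if some round uses a satisfying assignment, and at 0 otherwise**. The counter stays in $[0,w]$ throughout.

Let $(\theta_\mu,z_\mu)$, for $0\le\mu<M$, be the instructions of a round. We have $w+15\le M=O(\sigma^2)$. For an assignment $e$ to one group, let $e[\mu]$ be the value of $z_\mu$ if $z_\mu$ is a literal over that group, and 0 otherwise. Under a quadruple $(e,f,u,v)$, we then have
$$z_\mu=e[\mu]+f[\mu]+u[\mu]+v[\mu].$$
Note that $e[0]=e[1]=e[M-1]=0$. We also set $e[M]=0$.

## 4 Running a Program on Misperiods

By repeating elements, we may assume that $U=(U_0,\dots,U_{N-1})$ and $V=(V_0,\dots,V_{N-1})$, where $N$ is even and $N\ge10^5M^3$. Set
$$g=10M^2,\qquad K=MN,\qquad s=N^2,\qquad S=Ms,$$
$$\Lambda=2(K+g),\qquad h=\tfrac34\Lambda,\qquad q=S\Lambda+\tfrac12\Lambda.$$
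A block will have $q$ cells. A scan will drift by about $\Lambda$ cells per block, and it will execute $s$ rounds over $S$ blocks. Observe that
$$q+K+g=(S+1)\Lambda,\qquad q-K-g=S\Lambda,\qquad 9g^2<\Lambda/200.\tag{1}$$

### 4.1 The Layout of a Block

We index the cells of a block by $0,\dots,q-1$ and distinguish four families of indices. Below, $0\le u,v<N$ and $0\le\mu<M$.

* The *front slots* are $4gi$ for $i=1,\dots,2g$.
* The *probe* $(u,\mu)$ has rank $\rho=K-1-uM-\mu$ and index
$$\rho\Lambda+h+3M\mu+\theta_\mu+U_u[\mu]-(\lambda+g+\rho).$$
* The *target* $(v,\mu)$ has rank $\rho=vM+\mu$ and index
$$(vK+K-1)\Lambda+h+3M\mu-V_v[\mu]+\rho.$$
* The *rear slots* are $q-4gi$ for $i=1,\dots,2g$.

The $K$ probes appear in order of rank, and so do the $K$ targets. All probes lie between $\Lambda/2$ and the first target, whose index is $(K-1)\Lambda+h<q/10$. The last target lies below $q-\Lambda/4$. Thus the four families appear in the order listed. No two distinguished indices are adjacent, and $q-1$ is not distinguished.

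For $0\le i,j\le2g$, we define the block $B(i,j)$ as follows. All probes and the first $i$ front slots are long. All targets and the first $j$ rear slots are short. All other cells are plain. Then $|B(i,j)|=3q+i-j$, and for $Q=B(2g,2g)$ we have
$$B(i,2g)\sqsubseteq Q\sqsubseteq B(2g,j).\tag{2}$$

The probes and targets encode $U$ and $V$. The slots encode $e\in E$ and $f\in F$, through the blocks
$$X_0(e)=B(g+\lambda-1,\,2g),$$
$$X_\mu(e)=B(g+e[\mu]-e[\mu-1],\,2g)\qquad(1\le\mu<M),$$
$$Y_\mu(f)=\mathtt b\,B(2g,\,g+f[\mu+1]-f[\mu])\qquad(0\le\mu<M).$$
The *gadgets* of $e$ and $f$ are
$$X(e)=\mathtt c\,X_0(e)\cdots X_{M-1}(e),\qquad Y(f)=Y_0(f)\cdots Y_{M-1}(f).$$
Thus each pattern gadget begins with a toll, and each text block begins with a spare letter.

### 4.2 Matching Gadgets Greedily

**Lemma 3.** *For $e_0,\dots,e_{s-1}\in E$ and $f_0,\dots,f_s\in F$, let*
$$X=X(e_0)\cdots X(e_{s-1}),\qquad Y=Y(f_0)\cdots Y(f_{s-1})\,Y_0(f_s).$$
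*Then $X\sqsubseteq Y$. Moreover, $X\mathtt c\sqsubseteq Y$ if and only if $(e_\tau,f_\tau,U_u,V_v)$ satisfies $\Phi$ for some $0\le u,v<N$, where $\tau=vN+u$.*

*Proof.* The string $X$ has $S$ blocks and $Y$ has $S+1$ blocks. We compare the greedy scan of $X$ in $Y$ with a run of $s$ rounds started from 0. Round $\tau=vN+u$ uses the assignment $(e_\tau,f_\tau,U_u,V_v)$.

For $t=\tau M+\mu=vK+uM+\mu$, the *scheduled pair* number $t$ consists of probe $(u,\mu)$ in block $t$ of $X$ and target $(v,\mu)$ in block $t$ of $Y$. We execute instruction $\mu$ of round $\tau$ when the scan reads this probe. We end the round when the scan leaves $X(e_\tau)$.

We prove by induction over the cells of $X$ that *the collisions are exactly the scheduled pairs whose instructions increment the counter*. When the scan reaches a cell of $X(e_\tau)$, the induction hypothesis says that there have been $\tau\lambda+\gamma$ collisions, where $\gamma\in[0,w]$ is the current counter value.

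We first compute the levels. Consider a pattern cell of index $x$ in block $t=\tau M+\mu$, preceded in its block by all front slots and by $j$ probes. The toll and the deviations of the numbers of long slots from $g$ contribute weight $\lambda$ in each earlier gadget, and $\lambda+e_\tau[\mu]$ in the current one. By (1), the level of the cell is
$$t(S+1)\Lambda+x+g+j+\lambda+e_\tau[\mu]-\gamma.\tag{3}$$
Next, consider a text cell of index $y$ in block $t'=\tau'M+\mu'$, preceded in its block by $j$ targets and no rear slots. Its level is
$$t'S\Lambda+y-j-f_{\tau'}[\mu'].\tag{4}$$

Substituting the indices from Section 4.1, we find that the non-plain cells fall into three classes.

**(a) Pattern probes and text targets.** A pattern probe $(u',i)$ and a text target $(v',i')$ have levels
$$\big(t(S+1)+K-1-u'M-i\big)\Lambda+h+3Mi+\theta_i+U_{u'}[i]+e_\tau[\mu]-\gamma,\tag{5}$$
$$\big(t'S+v'K+K-1\big)\Lambda+h+3Mi'-V_{v'}[i']-f_{\tau'}[\mu'].\tag{6}$$
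The last four terms of (5) sum to at most $M$ in absolute value. Hence both residues modulo $\Lambda$ lie in $[h-M,\,h+3M^2]$.

**(b) Pattern targets and text probes.** Let such a cell have rank $\rho$ and second coordinate $i$. Up to an error of at most $M$, its residue is $\Lambda/4+3Mi+\rho$ for a pattern target, and $h+3Mi-g-\rho$ for a text probe. As $0\le\rho<K=\Lambda/2-g$, both residues lie in $[\Lambda/4-M,\,h-7M^2]$.

**(c) Slots and tolls.** Such a cell lies near a block boundary. Let $j$ be the number of blocks before that boundary. The level of the cell is within $9g^2$ of $j(S+1)\Lambda$ in the pattern, and within $9g^2$ of $jS\Lambda$ in the text.

The three ranges of residues are disjoint. By Lemma 1, colliding cells therefore belong to the same class. Class (b) yields no collision, since a short cell that starts on a long cell does not collide.

> **Claim.** Class (c) yields no collision.
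>
> *Proof.* Equal levels require $j(S+1)=j'S$, where $0\le j\le S$ and $0\le j'\le S+1$. Thus $(j,j')$ is $(0,0)$ or $(S,S+1)$.
>
> In the first case, the text cell is a front slot $y$ of block 0, and its level is $y$. The first toll has level $0\ne y$. A front slot $x$ of the first pattern block has level in $[x+1,x+2g]$. This range does not contain $y$, because $4g$ divides $y-x$.
>
> In the second case, the cells are rear slots $x$ and $y$ of the last blocks, and $y$ is short. All instructions have been executed, so $\gamma^*=\gamma-\lambda\in\{0,1\}$ is the result of the run. By (3), the pattern cell has level $S(S+1)\Lambda-(q-x)-\gamma^*$. The string $Y$ has $S(S+1)\Lambda$ non-short cells. Hence the text cell has level $S(S+1)\Lambda-(q-y)+i$, where $i\in[1,2g]$ counts the short cells from $y$ on. Equality gives $x-y=i+\gamma^*\in[1,2g+1]$, which is not a multiple of $4g$. ∎

It remains to consider class (a). If (5) equals (6), the residues give $|3M(i-i')|\le M+2$, so $i=i'$. The multiples of $\Lambda$ then give
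$$t+(t-t')S=v'K+u'M+i.$$
Both $t$ and the right-hand side lie in $[0,S)$. Hence $t'=t$, and the two cells form scheduled pair number $t$. For this pair, (5) equals (6) exactly when
$$\gamma=\theta_\mu+e_\tau[\mu]+f_\tau[\mu]+U_u[\mu]+V_v[\mu],$$
that is, exactly when the instruction increments the counter.

In that event, the collision does take place. Indeed, the only text cells of this level are the target and its successor. The probe is preceded by a plain cell, so by Lemma 1 it cannot start immediately after a short cell. This completes the induction.

At the end, the scan has consumed $S(S+1)\Lambda-\gamma^*$ non-short cells, and the last consumed cell is not short. Recall that $Y$ has $S(S+1)\Lambda$ non-short cells and ends with one. If $\gamma^*=0$, the scan thus ends exactly at the end of $Y$. If $\gamma^*=1$, a cell remains and supplies one more $\mathtt c$. ∎

## 5 A Reduction to $k$-Edit-Match

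Fix an integer $r\ge\max\{N^3,|E|+2s\}$. Choose a sequence $e_0,\dots,e_{r-1}$ over $E$ in which every element of $E$ appears at an index in $[s,r-s)$. Put
$$\eta=M(g+1),\qquad H=4\eta,\qquad L=3Mq+\eta,\qquad J_0=11r+1.$$
Every gadget $Y(f)$ has length $L$, and every gadget $X(e)$ has length $M(3q-g)+\lambda$.

The *marker* is $D=\mathtt d^H$, where $\mathtt d$ is our fourth letter. We define
$$P=(DQ^M)^{5r}\;X(e_0)\cdots X(e_{r-1})\;Q^{M-1}\,(Q^MD)^{5r},$$
$$k=J_0(L+H)+H-|P|+(r-s-1).$$
A text is *admissible* if it has the form $D\,Y(f_0)\,D\,Y(f_1)\,D\cdots Y(f_\ell)\,D$ with all $f_j\in F$.

The pattern has $MJ_0-1$ blocks, one fewer than $J_0$ text gadgets have. Intuitively, the threshold pays for the difference in length and for all but $s+1$ tolls.

Expanding the definition gives
$$k=10r\eta+r(5\eta+Mg-\lambda+1)+3q+9\eta-s-1.$$
Since $3q\le24M^2N^3\le r\eta$, we obtain
$$10r\eta\le k\le18r\eta<5rH.\tag{7}$$

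### 5.1 Building an Occurrence

**Lemma 4.** *Suppose that $(e_i,f,U_u,V_v)$ satisfies $\Phi$ and $s\le i<r-s$. Let $W$ be an admissible text with $J_0$ gadgets, of which gadget number $5r+i$ is $Y(f)$. Then $P$ and $W$ have an alignment of cost $k$.*

*Proof.* Let $i_0=i-(vN+u)$, so that $0\le i_0$ and $i_0+s<r$. We process $P$ in three phases.

1. Before the toll of $X(e_{i_0})$, we embed each pattern block into the text block with the same number, using (2).
2. We embed $X(e_{i_0})\cdots X(e_{i_0+s-1})$ and the following toll into the next $S+1$ text blocks, using Lemma 3.
3. We embed each remaining pattern block into the text block whose number is larger by one, using (2).

In phases 1 and 3, each toll is substituted by the spare letter of the next text block. Every marker of $P$ falls on a marker of $W$ and is matched. The remaining letters of $W$ are inserted. There are no deletions and $r-s-1$ substitutions, so the cost is $|W|-|P|+r-s-1=k$. ∎

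### 5.2 Anchoring an Occurrence

For the converse, we first show that every occurrence drifts by exactly one block.

**Lemma 5.** *Suppose that $P$ has a $k$-occurrence in an admissible text. Then there are integers $j_1,j_2\ge1$ and a concatenation $T^\circ$ of $j_1+r+j_2$ text gadgets such that*
$$P^\circ=Q^{Mj_1}\,X(e_0)\cdots X(e_{r-1})\,Q^{Mj_2-1}$$
*becomes a subsequence of $T^\circ$ after at most $r-s-1$ of its letters are removed.*

*Proof.* By (7), one of the first $5r$ markers of $P$ has a matched letter. Take the leftmost such marker, and call its last matched letter the *left anchor*. Define the *right anchor* symmetrically among the last $5r$ markers. Suppose that $i_1$ markers precede the former marker and $i_2$ follow the latter. These markers are entirely unmatched, so they cost at least $(i_1+i_2)H\ge(i_1+i_2)\eta$.

Restrict the alignment to the part strictly between the anchors, and remove the unmatched remainders of their two markers in $P$. We obtain an alignment of strings $P'$ and $T'$ with the following shape.

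* $P'$ has $MJ-1$ blocks, where $J=J_0-i_1-i_2$.
* $T'$ consists of $J'\ge0$ whole gadgets separated by markers, possibly with further letters $\mathtt d$ at its ends. Thus $|T'|\ge J'(L+H)-H$.

The cost of this alignment is at most
$$k'=k-(i_1+i_2)\eta=J(L+H)-H-|P'|+r-s-1.$$

We show that $J'=J$. For a part of the alignment, count the letters other than $\mathtt c$ on each side. Define its *excess* as the count in the text minus the count in the pattern. The excess of a part never exceeds its cost. The strings $T'$ and $P'$ contain $J'Mq$ and $(MJ-1)q+r$ letters $\mathtt c$, respectively. Hence the total excess $\xi$ satisfies
$$\xi\ge k'+(J'-J)(2Mq+5\eta)-q.\tag{8}$$
This rules out $J'>J$.

Suppose that $J'<J$, and let $\Delta=(J-J')M-1\ge14$. At any point of the alignment, define the *offset* as the number of letters $\mathtt c$ read in $T'$, minus the number of non-toll letters $\mathtt c$ read in $P'$. The offset moves from 0 to $-\Delta q$ in steps of at most one. For each $j\in[0,\Delta)$, there is thus a part of the alignment on which it falls from $-jq-\lceil q/10\rceil$ to $-(j+1)q+\lceil q/10\rceil$ while staying between these values. These $\Delta$ parts are disjoint.

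> **Claim.** On each of these parts, the cost is larger than the excess by at least $2.3q$.
>
> *Proof.* Let the part have cost $C$ and read $A$ non-toll letters $\mathtt c$ of $P'$. It then reads $A-\ell$ letters $\mathtt c$ of $T'$, where $\ell\ge0.79q$. In particular, $C\ge\ell$.
>
> The string $\mathtt{aa}$ occurs only in long cells, whose indices are below $q/10$. If the $\mathtt{aa}$ of a probe were matched to two consecutive text letters, the offset would be at distance less than $q/10$ from a multiple of $q$. Thus every probe within the part incurs its own edit, and $C\ge K\lfloor(A-1)/q\rfloor\ge K(A/q-1)$.
>
> Attach each marker to the block that follows it. A whole block then has $2q\pm2H$ letters other than $\mathtt c$. In a fragment of a block, the number of such letters is within $2K$ of twice the number of non-toll letters $\mathtt c$. On each side, the part covers at most $A/q$ whole blocks and two fragments. Its excess is therefore at most
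> $$-2\ell+4HA/q+8K\;\le\;-2\ell+4H(C/K+1)+8K\;\le\;-2\ell+C/100+9K.$$
> The cost minus the excess is thus at least $2.99\ell-9K\ge2.3q$. ∎

We have $5\eta\le0.01Mq$. By (8) and the claim, the total cost is at least
$$k'-2.01(\Delta+1)q-q+2.3\Delta q=k'+(0.29\Delta-3.01)q>k',$$
a contradiction. Hence $J'=J$.

At most $k'$ letters of $T'$ are unmatched. Consequently, at most $k'-(|T'|-|P'|)\le r-s-1$ letters of $P'$ are unmatched. Erasing all letters $\mathtt d$ from both strings gives the statement, with $j_1=5r-i_1$ and $j_2=5r-i_2+1$. ∎

### 5.3 Counting the Tolls

The letters removed in Lemma 5 need not be tolls, and their removal could disturb the program. We show that this brings no advantage. The argument is a variant of the furthest-reaching-path induction of [14, 15].

**Lemma 6.** *If the conclusion of Lemma 5 holds, then the Four-List-SAT instance has a solution.*

*Proof.* Suppose that it has none. Let $x_i$ be the position of the toll of $X(e_i)$ in $P^\circ$. Let $b_i$ be the number of blocks before this toll, which is a multiple of $M$. Denote by $y_i$ and $y_i'$ the starting positions of blocks $b_i$ and $b_i+1$ of $T^\circ$.

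For $x\ge x_i$, let $G_i(x)$ be the image of position $x$ under the greedy scan that starts at $x_i$ in $P^\circ$ and at $y_i$ in $T^\circ$. By Lemma 3,
$$G_i(x_{i+s}-1)<y'_{i+s}\le G_i(x_{i+s})\qquad\text{whenever } i+s<r.\tag{9}$$

> **Claim.** If $i+s+1<r$ and $x_{i+1}\le x\le x_{i+s}$, then $G_{i+1}(x)\le G_i(x-1)$.
>
> *Proof.* Otherwise, $G_{i+1}(x)$ is an occurrence of $P^\circ[x]$ after $G_i(x-1)$, so $G_i(x)\le G_{i+1}(x)$. This inequality persists at all later positions. By (9), we get $G_{i+1}(x_{i+s})\ge y'_{i+s}$ and $G_{i+1}(x_{i+s+1}-1)<y'_{i+s+1}$. Thus $X(e_{i+s})$ embeds into $M$ text blocks. However, it has $Mq+1$ letters $\mathtt c$, and they have only $Mq$. ∎

Fix the embedding $\pi$ given by Lemma 5. Let $R(x)$ be the number of removed letters at positions up to and including $x$. The *surplus* at $x$ is the number of tolls at these positions, minus $R(x)$. It is 0 before the first position and at least $s+1$ at the last. It changes by at most one at a time, and it rises only at tolls that are not removed.

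Let $x_j$ be the first position with surplus $s+1$. Let $x_i$ be the last earlier position at which the surplus rises from 0 to 1. Then $R(x_i)=i$ and $R(x_j)=j-s$, and the surplus lies in $[1,s]$ on $[x_i,x_j)$.

We locate $\pi(x_i)$ and $\pi(x_j)$ by counting letters $\mathtt c$.

* Up to and including $x_i$, at least $b_iq+(i+1)-i$ of them are embedded. Only $b_iq$ precede $y_i$. Hence $\pi(x_i)\ge y_i$, and so $\pi(x_i)\ge G_i(x_i)$.
* From $x_j$ on, the pattern has $r-j$ tolls and at most $(r-s-1)-(j-s)=r-j-1$ removed letters. It has as many blocks there as $T^\circ$ has from $y'_j$ on. Hence $\pi(x_j)<y'_j$.

Extend $\pi$ to the removed positions of $[x_i,x_j]$ by setting $\pi(x)=\pi(x-1)$. We prove by induction that
$$\pi(x)\ge G_{R(x)}(x)\qquad\text{for }x_i\le x\le x_j.$$
The case $x=x_i$ was shown above. Let $x>x_i$ and $\ell=R(x-1)$. If position $x$ is not removed, the inequality follows from the definition of the greedy scan.

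If it is removed, then $x<x_j$. The surplus is at least 1 at $x$ and at most $s$ at $x-1$, which gives $x_{\ell+1}\le x\le x_{\ell+s}$. Moreover, $\ell+1+s\le R(x_j)+s=j<r$. The claim now yields
$$\pi(x)=\pi(x-1)\ge G_\ell(x-1)\ge G_{\ell+1}(x).$$

For $x=x_j$, we obtain $\pi(x_j)\ge G_{j-s}(x_j)\ge y'_j$ by (9). This contradicts $\pi(x_j)<y'_j$. ∎

We now assemble the reduction. An additional parameter $p$ lets us lengthen the pattern without changing $k$.

**Proposition 7.** *Consider a Four-List-SAT instance with $M$, $N$ and $r$ as above, and an integer $p\ge0$. One can construct an equivalent instance of $k$-Edit-Match over four letters with*
$$k=\Theta(M^3r),\qquad m=\Theta\big(M^3N^3(r+p)\big),\qquad n=\Theta\big(m\lceil|F|/r\rceil\big)$$
*in $O(n)+\sigma^{O(1)}$ time.*

*Proof.* Fix any $f_*\in F$. The pattern is $P^*=P\,(Y(f_*)D)^p$ and the threshold is $k$. Split $F$ into $\lceil|F|/r\rceil$ groups of at most $r$ elements. Surround each group with $J_0+p$ copies of $f_*$ on either side, and concatenate the results. Let $T$ be the admissible text of this sequence. The size bounds follow from (7) and $q=\Theta(M^2N^3)$.

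A $k$-occurrence of $P^*$ contains a $k$-occurrence of $P$. By Lemmas 5 and 6, it implies that a solution exists.

Conversely, let $(e_i,f,U_u,V_v)$ be a solution with $s\le i<r-s$. Take the admissible fragment $W$ of $T$ with $J_0$ gadgets in which gadget number $5r+i$ is the copy of $Y(f)$ inside its group. This fragment extends beyond the end of the group and is followed by $(Y(f_*)D)^p$. Hence the alignment of Lemma 4 extends to $P^*$ at no cost. ∎

## 6 An $\frac nm k^{8/3-o(1)}$ Lower Bound

It remains to choose the lengths of the four lists.

**Theorem 8.** *Fix $\kappa\in(3/8,1)$, $\zeta\ge1$ and $\varepsilon>0$. Unless the Formula-SAT Hypothesis fails, $k$-Edit-Match cannot be solved in time*
$$O\!\left(\frac nm\,\min\{k^{8/3},\,k^{4/3}m^{2/3}\}\cdot m^{-\varepsilon}\right),$$
*even on instances over four letters with $k=m^{\kappa+o(1)}$ and $n=m^{\zeta+o(1)}$. In particular, it cannot be solved in $\tilde O(n+\frac nm k^{8/3-\varepsilon})$ time.*

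*Proof.* Let $\Phi$ have $\nu$ variables and size $2^{o(\nu)}$. Put
$$\alpha=\tfrac13\min\{\kappa,1-\kappa\},\qquad \omega=\zeta-1+2\kappa+2\alpha,\qquad x=2^{\nu/\omega}.$$
Then $M=x^{o(1)}$. Split the variables into four groups whose lists of all assignments have lengths
$$|E|=\Theta(x^\kappa),\qquad |F|=\Theta(x^{\kappa+\zeta-1}),\qquad |U|,|V|=\Theta(x^\alpha).$$
Pad $U$ and $V$ to a common length $N=x^{\alpha+o(1)}$, as required in Section 4. Since $3\alpha\le\kappa$, we can take $r=x^{\kappa+o(1)}$. Let $p=\lceil x^{1-3\alpha}\rceil$. Since $\kappa\le1-3\alpha$, Proposition 7 produces an instance with
$$k=x^{\kappa+o(1)},\qquad m=x^{1+o(1)},\qquad n=x^{\zeta+o(1)}.$$
It has a $k$-occurrence if and only if $\Phi$ is satisfiable.

We have
$$2\kappa+2\alpha=\min\{\tfrac83\kappa,\ \tfrac43\kappa+\tfrac23\}>1.$$
Thus $\omega>\zeta$, and the assumed algorithm runs in $x^{\omega-\varepsilon+o(1)}$ time. Including the construction, we decide satisfiability in $O(2^{(1-\delta)\nu})$ time for any $0<\delta<\min\{\varepsilon,\omega-\zeta\}/\omega$. The last statement follows by taking $\kappa=1/2$ and $\zeta=1$. ∎

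PILLAR operations take constant time after linear-time preprocessing [8], so the theorem also excludes $O(\frac nm k^{8/3-\varepsilon})$ time in that model. Together with [13], it places the largest threshold that admits near-linear time between $m^{1/3}$ and $m^{3/8+o(1)}$. The previous upper limit was $m^{1/2+o(1)}$.
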